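\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\sG}{{}^{*}\Gamma}
\newcommand{\sZ}{{}^{*}\Z}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}{Corollary}
\newtheorem{lemIntro}{Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Stable acylindrically hyperbolic groups have the\\ dimensional order property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group, possibly with torsion and possibly not finitely generated. We show that if the theory of $G$ is stable, then it has the DOP, the DIDIP and the OTOP, and it is deep. Consequently the theory of every acylindrically hyperbolic group, stable or not, has the maximal number of $\aleph_1$-saturated models in arbitrarily large cardinalities.
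\end{abstract}

\section{Introduction}

The nonabelian free groups share a single first order theory $T_{fg}$ \cite{Sela6,KM}. Sela showed that it is stable, as are the theories of torsion-free hyperbolic groups \cite{Sela8} and of free products of two stable groups \cite{Sela10}. For a stable theory that is not superstable, one can only hope to classify the $\aleph_1$-saturated models. Pillay and Sklinos \cite{PS} ruled this out for $T_{fg}$ by proving that it has the \emph{dimensional order property} (DOP). Their proof uses a theorem of Byron and Sklinos \cite{BS}, and through it Sela's analysis of the definable sets of a free group.

Unless they are virtually cyclic, hyperbolic groups and nontrivial free products are \emph{acylindrically hyperbolic}: they have a non-elementary acylindrical action on a hyperbolic space \cite{Osin}. This class also contains the non-elementary relatively hyperbolic groups with proper parabolic subgroups, most mapping class groups, and many others. None of its members is superstable \cite[Theorem 8.1]{DGO}. We extend the theorem of Pillay and Sklinos to the whole class, assuming only the stability needed to speak of the DOP. We also obtain three further nonstructure properties, all defined in Section \ref{Stability}.

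\begin{thmIntro}\label{Main}
Let $G$ be an acylindrically hyperbolic group whose theory is stable. Then $Th(G)$ has the DOP. Moreover it has the DIDIP and the OTOP, and it is deep.
\end{thmIntro}

In particular this holds for every noncyclic torsion-free hyperbolic group and, by \cite{Sela10}, for every free product of two nontrivial stable groups other than $\Z/2*\Z/2$. We have not found the last three properties in the literature even for $T_{fg}$. We do not determine which acylindrically hyperbolic groups are stable, but for counting models this is unnecessary.

\begin{corIntro}\label{Many}
Let $G$ be any acylindrically hyperbolic group, and let $\lambda=\lambda^{\aleph_0}>2^{\aleph_0}$ be regular. Then $Th(G)$ has $2^\lambda$ nonisomorphic $\aleph_1$-saturated models of cardinality $\lambda$.
\end{corIntro}

In \cite{PS} the DOP comes from the orthogonality of the centralizers of two independent generics. We prove a sharp form of this, in which the second element is arbitrary.

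\begin{lemIntro}\label{Orth}
Let $G$ be as in Theorem \ref{Main}. In a saturated model of $Th(G)$, let $a$ be a generic of the connected component and let $b$ be any element. Then $C(a)$ and $C(b)$ are orthogonal if and only if $b$ is not conjugate into $C(a)$.
\end{lemIntro}

Section \ref{Stability} reduces these results to three statements about one explicit group $\Gamma$, introduced below. The remaining sections prove those statements. We use no quantifier elimination, and none of the results of Sela or Kharlampovich--Myasnikov. Instead, in Section \ref{Words} we extract normal forms from the projection complexes of \cite{BBF,BBFS}. In Section \ref{Closed} we study nonstandard words, using the graphs of Stallings \cite{Stallings} and an unfolding argument in the spirit of Whitehead's cut vertex lemma. In Section \ref{Generic} we deduce that the elements whose normal form involves only finitely many different letters form an elementary subgroup of a nonstandard extension of $\Gamma$. That subgroup has the automorphisms we need.

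We fix an acylindrically hyperbolic group $G$ and put $T=Th(G)$. Let $N$ be the largest finite normal subgroup of $G$ \cite[Theorem 6.14]{DGO}. For a set $Z$, with free group $F(Z)$, put
$$\Gamma(Z)=G*_N(N\times F(Z)).$$
Throughout, $Z$ is an arbitrary infinite set and $\Gamma=\Gamma(Z)$. Bars denote quotients by $N$, so $\bar\Gamma=\bar G*F(Z)$. The following is immediate from the presentation of $\Gamma$ and the description of centralizers in a free product.

\begin{fact}\label{Basic}
\begin{itemize}
\item[(i)] Elements of $\Gamma\setminus N$ have infinitely many conjugates. Hence $N$ is $\emptyset$-definable.
\item[(ii)] Permutations of $Z$ induce automorphisms of $\Gamma$. So does $z_i\mapsto g_iz_ih_i$ $(i\le m)$, if the $z_i\in Z$ are distinct, all $g_i,h_i$ lie in $\Gamma(Z\setminus\{z_1,\dots,z_m\})$, and each $g_ih_i$ centralizes $N$.
\item[(iii)] Let $z\in Z$ and $b\in\Gamma\setminus N$. If $b$ lies in $\Gamma(Z\setminus\{z\})$ or in $N\times\gen z$, then so does $C(b)$. If $b$ is conjugate into neither, the image of $C(b)$ in $\bar\Gamma$ is cyclic.
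\item[(iv)] We have $C(z)=N\times\gen z$. Hence $\gen z$ is the definable set $P(z):=\{z^ix^{|N|}: 0\le i<|N|,\ x\in C(z)\}$.
\end{itemize}
\end{fact}

\section{Stability}\label{Stability}

Our references are \cite{Shelah}, Chapter 1 of \cite{Pillay}, and \cite{LS} for the DIDIP. For a countable theory that is stable but not superstable, the $a$-models are the $\aleph_1$-saturated models. Two definable sets are \emph{orthogonal} if each stationary type concentrated on the first is orthogonal to each stationary type concentrated on the second.

\begin{definition}
A countable complete stable theory
\begin{itemize}
\item[(i)] has the \emph{DOP} if there are $a$-models $M_1,M_2$, independent over a common $a$-submodel $M_0$, and a nonalgebraic type over the $a$-prime model over $M_1\cup M_2$ that is orthogonal to $M_1$ and to $M_2$;
\item[(ii)] has the \emph{DIDIP} if there are $a$-models $M_0\prec M_1\prec\cdots$ and a nonalgebraic type over the $a$-prime model over $\bigcup_nM_n$ that is orthogonal to every $M_n$;
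\item[(iii)] is \emph{deep} if there are $a$-models $M_n$ and elements $x_n$ such that $tp(x_n/M_n)$ is regular, $M_{n+1}$ is $a$-prime over $M_nx_n$, and $tp(x_{n+1}/M_{n+1})$ is orthogonal to $M_n$;
\item[(iv)] has the \emph{OTOP} if there is a partial type $p(\bar x,\bar y,\bar u)$ such that for every binary relation $R$ on a set $I$, some model contains tuples $(\bar a_i)_{i\in I}$ and realizes $p(\bar a_i,\bar a_j,\bar u)$ exactly when $(i,j)\in R$.
\end{itemize}
\end{definition}

\begin{fact}\label{StabFacts}
Consider a countable complete theory, assumed stable in (i)--(iii).
\begin{itemize}
\item[(i)] Let $a,a'$ be independent realizations of one type over a model $M$. A stationary type over $a$ is orthogonal to $M$ if and only if it is orthogonal to its copy over $a'$.
\item[(ii)] There is an $a$-prime model over every set. If $M$ is an $a$-model, then $c$ dominates over $M$ the $a$-prime model over $Mc$.
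\item[(iii)] Every set $B$ lies in a model $M$ that is locally atomic over $B$: for $v\in M$ and each formula $\phi$, some formula of $tp(v/B)$ implies $tp_\phi(v/B)$.
\item[(iv)] If the theory is unstable, or stable with the DOP, and $\lambda=\lambda^{\aleph_0}>2^{\aleph_0}$ is regular, then it has $2^\lambda$ nonisomorphic $\aleph_1$-saturated models of cardinality $\lambda$ \cite[Chapters VIII and X]{Shelah}.
\end{itemize}
\end{fact}

By (iv), Corollary \ref{Many} follows from Theorem \ref{Main}. The next proposition reduces the theorem to statements about $\Gamma$. The witness for the DOP in its proof is the one used in \cite{PS}.

\begin{proposition}\label{Reduction}
Suppose that the following hold for every infinite $Z$ and every $z\in Z$.
\begin{itemize}
\item[(A)] $\Gamma(Z_0)\prec\Gamma$ for all $Z_0\subseteq Z$. In particular $G\prec\Gamma$.
\item[(B)] Every subset of $\gen z^k$ definable with parameters in $\Gamma$ is definable with parameters in the group $\gen z$.
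\item[(C)] Let $b\in\Gamma$ not be conjugate into $C(z)$, and let $\phi(x,y)$ be a formula over $\Gamma$ with at most $k$ solutions $x$ for each $y$. Then only finitely many $x\in\gen z$ satisfy $\exists y\in C(b)\,\phi(x,y)$.
\end{itemize}
Then Lemma \ref{Orth} and Theorem \ref{Main} hold.
\end{proposition}

For torsion-free hyperbolic groups and for free products, the elementary equivalence in (A) is due to Sela \cite{Sela7,Sela10}. For arbitrary $G$, Andr\'e and Fruchter \cite{AF} proved that the inclusion of $G$ in $\Gamma(\{z\})$ preserves $\exists\forall\exists$-formulas. We need all formulas, and we prove (A) together with (B) and (C).

\begin{proof}
Assume that $T$ is stable, and work in a saturated elementary extension of $\Gamma$. Fix $z\in Z$ and put $\Gamma'=\Gamma(Z\setminus\{z\})$, which is a model by (A). By Fact \ref{Basic}(ii), $tp(z/\Gamma')$ is invariant under translation by $C_{\Gamma'}(N)$. So the finite index subgroup $C(N)$ is connected, and $z$ is generic in it over $\Gamma'$. Let $p_0\in S(\emptyset)$ be its generic type. The elements of $Z$ are independent realizations of $p_0$.

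By stability $P(z)$ is stably embedded, so by (B) its induced structure is that of a model of $Th(\Z,+)$. Thus it has $U$-rank $1$, and finitely many translates of any infinite definable subset cover it. For $a\models p_0$ let $q_a$ be the generic type of $P(a)^0$, a regular stationary type over $a$.

\medskip\noindent\emph{Claim 1.} Lemma \ref{Orth} holds.

\noindent\emph{Proof of Claim 1.} We may take $a=z$. If $b$ is conjugate into $C(z)$, then $C(b)$ contains a conjugate of $P(z)$, so the centralizers are not orthogonal. Suppose that $b$ is not conjugate into $C(z)$ and that the centralizers are not orthogonal. As $C(z)=N\times P(z)$, there are $x\in P(z)$, $y\in C(b)$ and a set $D\ni z,b$ with $x\in acl(Dy)\setminus acl(D)$. So some formula $\phi(x,y,\bar d)$ has at most $k$ solutions for each $y$, while $\exists y\in C(b)\,\phi(x,y,\bar d)$ defines an infinite subset of $P(z)$. Some $m$ translates of this subset cover $P(z)$. For fixed $k$ and $m$, the existence of such $b$ and $\bar d$ is a first order property of $z$. Hence it holds in $\Gamma$, contradicting (C).

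\medskip
Write $[b]$ for the conjugacy class of the subgroup $C(b)$, an imaginary. An element of $C(z)\setminus N$ that centralizes $N$ has centralizer $C(z)$. So by Claim 1, if $a,a'\models p_0$ and $[a]\ne[a']$, then $P(a)$ and $P(a')$ are orthogonal.

\medskip\noindent\emph{Claim 2.} Let $M$ be a model and $a\models p_0$. If $[a]\notin M^{eq}$, and in particular if $a\models p_0|M$, then $q_a$ is orthogonal to $M$.

\noindent\emph{Proof of Claim 2.} Let $a'$ be an independent copy of $a$ over $M$. Then $[a]\notin M^{eq}$ if and only if $[a]\ne[a']$. This holds for independent realizations of $p_0$, since it holds for distinct elements of $Z$. Now apply Fact \ref{StabFacts}(i).

\medskip\noindent\emph{The DOP.} Let $e_1,e_2$ be independent realizations of $p_0$ over an $a$-model $M_0$, and let $M_i$ be $a$-prime over $M_0e_i$. By domination, $M_1$ and $M_2$ are independent over $M_0$. Hence $c=e_1e_2$ realizes both $p_0|M_1$ and $p_0|M_2$, and $q_c$ is orthogonal to both models. Its nonforking extension to the $a$-prime model over $M_1\cup M_2$ is the required type.

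\medskip\noindent\emph{The DIDIP.} Choose a chain of $a$-models $M_n$ with $e_n\in M_{n+1}$ realizing $p_0|M_n$. Let $D_n$ be the definable set of all elements
$$e_0(e_1(\cdots(e_nx^2)^2\cdots)^2)^2 .$$
These sets decrease, and each contains a realization of $p_0$, obtained by taking $x=1$. So the $a$-prime model over $\bigcup_n M_n$ contains some $c\models p_0$ lying in every $D_n$.

Suppose for a moment that instead $m,e_0,\dots,e_{n-1}\in\Gamma'$ and $e_n=z$. Every element of $D_n(\Gamma)$ then has nonzero exponent sum in $z$. It is not conjugate into $\Gamma'$, so its class differs from $[m]$ by Fact \ref{Basic}. By definability of $p_0$, no element of $D_n$ has class $[m]$ whenever $e_n$ realizes $p_0$ independently of $m,e_0,\dots,e_{n-1}$. Therefore $[c]\notin M_n^{eq}$, and $q_c$ is orthogonal to every $M_n$.

\medskip\noindent\emph{Depth.} Start with an $a$-model $M_0$ and $c_0\in M_0$ realizing $p_0$. Given $M_n$ and $c_n$, take $g_n\in M_n$ realizing $p_0|c_n$, and take $x_n\models q_{c_n}|M_n$. Let $M_{n+1}$ be $a$-prime over $M_nx_n$, and put $c_{n+1}=g_nx_n$. Since $g_n$ is independent from $x_n$, we have $c_{n+1}\models p_0$. For distinct $z,z'\in Z$ the classes $[z'z^k]$, $k\in\Z$, are distinct, as one sees in the abelianization of $F(Z)$. So $x_n$ is definable over $g_n,c_n,[c_{n+1}]$. Hence $[c_{n+1}]\notin M_n^{eq}$, and $q_{c_{n+1}}$ is orthogonal to $M_n$.

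\medskip\noindent\emph{The OTOP.} Let $R\subseteq I^2$, and let $Z$ contain distinct elements $a_i,b_i$ for $i\in I$. Put $c_{ij}=a_ib_j$. By Fact \ref{Basic}, $c_{ij}\models p_0$ and $P(c_{ij})\cap\Gamma=\gen{c_{ij}}$. The classes $[c_{ij}]$ are distinct, again by abelianizing. Let $\bar u$ consist of independent realizations of the types $q_{c_{ij}}|\Gamma$ for $(i,j)\in R$, and let $M$ be locally atomic over $\Gamma\bar u$.

Let $(k,l)\notin R$ and $v\in P(c_{kl})\cap M$. By orthogonality $v$ is independent from $\bar u$ over $\Gamma$, so $tp(v/\Gamma\bar u)$ is finitely satisfiable in $\Gamma$. Local atomicity for the formula $x=y$ then gives $v\in\Gamma$. Thus $P(a_ib_j)\cap M$ contains an element different from all the powers of $a_ib_j$ exactly when $(i,j)\in R$.
\end{proof}

Stability plays no part in the rest of the paper.

\section{Normal words}\label{Words}

Let $L$ be a group and $X\subseteq L\setminus\{1\}$ a set of \emph{letters}. Sets of letters are always closed under inversion. Let $W$ be the group of reduced words in $X$. It is a free product of cyclic groups, in which a letter has order two if it is an involution of $L$ and infinite order otherwise. The \emph{value} of a word is its image in $L$. A \emph{concatenation} is a product of words in which no cancellation occurs.

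\begin{definition}
A \emph{system of normal words} for $L$ is a subset of $W$ with the following properties.
\begin{itemize}
\item[(N1)] It contains $X$, it is closed under inverses and subwords, and every element of $L$ is the value of exactly one normal word.
\item[(N2)] If $u,v,w$ are normal and $w$ has the same value as $uv$, then there are concatenations
$$u=u_1\alpha p,\qquad v=p^{-1}\beta v_1,\qquad w=u_1\gamma v_1\qquad\text{with } |\alpha|,|\beta|,|\gamma|\le7 .$$
\end{itemize}
\end{definition}

\begin{lemma}\label{Local}
(i) In (N2), every common prefix of $u^{-1}$ and $v$ has length at most $|p|+7$.

(ii) A reduced word is normal if all its subwords of length at most $8$ are normal.
\end{lemma}
\begin{proof}
(i) Suppose that $u=u_2q^{-1}$ and $v=qv_2$ with $|q|>|p|+7$. Then $w=u_2\omega v_2$, where $\omega$ is a nonempty normal word of trivial value. This contradicts (N1).

(ii) Write the word as $ux$ with $x$ a letter. By induction $u$ is normal. Apply (N2) with $v=x$, so that $p$ is empty. The normal words $\gamma v_1$ and $\alpha x$ have the same value, so they are equal and $w=ux$.
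\end{proof}

The hypothesis on $G$ enters through the next statement. The group $G$ has a loxodromic WPD element $a$ whose maximal elementary subgroup is $\gen a\times N$ (\cite[\S6.2]{DGO}, \cite[Lemma 5.6]{Hull}). The translates of its quasi-axis satisfy the projection axioms (\cite{BBF}, \cite[\S\S4.5, 6.1]{DGO}). After a bounded equivariant perturbation they satisfy the strong projection axioms \cite[Theorem 4.1]{BBFS}. The properties of standard paths below are then \cite[Proposition 2.3, Lemma 2.4, Corollary 2.5, Lemma 3.6]{BBFS}.

\begin{fact}\label{Proj}
The group $\bar G$ has a proper malnormal infinite cyclic subgroup $Y_0=\gen a$ with the following structure on its left cosets. There are $\bar G$-invariant numbers $d_Y(Y',Y'')$, for $Y\neq Y',Y''$, with $d_{Y_0}(Y',a^nY'')\to\infty$ as $n\to\infty$. Any two cosets $Y',Y''$ are joined by a \emph{standard path} $[Y',Y'']$, a finite sequence of distinct cosets. For some constant $\kappa$:
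\begin{itemize}
\item[(i)] translates, reverses and subpaths of standard paths are standard;
\item[(ii)] all but at most two terms of $[Y',Y'']$ lie on $[Y',Y]$ or on $[Y,Y'']$;
\item[(iii)] a sequence $Y_1,\dots,Y_m$ is standard if each $[Y_i,Y_{i+1}]$ has exactly two terms and $d_{Y_i}(Y_{i-1},Y_{i+1})>\kappa$ for $1<i<m$.
\end{itemize}
\end{fact}

\begin{proposition}\label{System}
The group $\bar G$ has a system of normal words with a letter $b\notin\gen a$ such that the word $a^{n_1}b\,a^{n_2}b\cdots a^{n_m}b$, of length $2m$, is normal whenever all the $n_i$ are large enough.
\end{proposition}
\begin{proof}
By malnormality $\bar G$ acts freely on ordered pairs of distinct cosets, so we can choose points $\rho(Y,Y')\in Y$ equivariantly. Let $g,h\in\bar G$ and $[gY_0,hY_0]=(Y_1,\dots,Y_m)$. Join $g$ to $h$ by the sequence
$$g,\ \rho(Y_1,Y_2),\ \rho(Y_2,Y_1),\ \rho(Y_2,Y_3),\ \dots,\ \rho(Y_m,Y_{m-1}),\ h,$$
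with repetitions deleted. By (i), this family of sequences is closed under translation, reversal and passage to consecutive terms. If $g_0,\dots,g_k$ is such a sequence, declare the word with letters $g_{i-1}^{-1}g_i$ to be normal. Let $X$ be the set of letters that occur. Then (N1) holds.

Consider a triangle with corners $g,h,k$. By (i), the common terms of the two standard paths issuing from $gY_0$ form an initial segment of both. Call the last of them $Y_g$, and define $Y_h,Y_k$ likewise. On $[gY_0,hY_0]$, the term $Y_h$ cannot come strictly before $Y_g$. Otherwise both would lie on the two paths issuing from $kY_0$, in opposite orders. By (ii), at most two terms lie between $Y_g$ and $Y_h$. The two sequences of points issuing from $g$ agree up to their first point in $Y_g$, and similarly at the other corners. What remains of each side meets at most four cosets, so it has at most eight points. This proves (N2).

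Finally choose $Y$ such that $[Y_0,Y]$ has two terms. After translating by a power of $a$ we have $\rho(Y_0,Y)=1$. Put $b=\rho(Y,Y_0)$. For large $n$ we have $d_{Y_0}(b^{-1}Y_0,a^nbY_0)>\kappa$, and the last assertion follows from (iii).
\end{proof}

We extend this system to $\bar\Gamma=\bar G*F(Z)$. Every $z^n$ with $z\in Z$ and $n\ne0$ is a new letter. The normal word of an element is the concatenation of the normal words of its syllables, the free factors being $\bar G$ and the groups $\gen z$. Properties (N1) and (N2) persist. From now on $X$ and $W$ refer to $\bar\Gamma$.

To keep track of $N$ we use the group
$$\widetilde W=\{(w,g)\in W\times\Gamma : w\text{ has value }gN\},\qquad \pi(w,g)=g .$$
It is an extension of $W$ by $N$. We write $\widetilde K$ for the preimage of $K\le W$. Free products in $W$ lift to amalgams over $N$. For $g\in\Gamma$ we put $\hat g=(w,g)$ with $w$ normal, and call $w$ \emph{the word of $g$}.

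\medskip
We now pass to an $\aleph_1$-saturated nonstandard universe in which $(\sZ,+,1)$ is strongly $\aleph_0$-homogeneous. A special model of suitable cardinality will do. We keep the stars on $\sG$ and $\sZ$, and drop them from $X,W,Z$ and related objects. Words, products, generated subgroups, free products and normal closures are meant internally. \emph{Finite} always means standard finite. A subgroup of $W$ is \emph{small} if it is generated by finitely many words.

A hyperfinitely generated $K\le W$ is the fundamental group of its \emph{core graph} \cite{Stallings}, the union of the reduced loops at the base vertex of the Schreier graph. We write $\bar e$ for the reverse of an edge or path $e$, and $\lambda(e)$ for its label. A loop labelled by a letter of order two satisfies $e=\bar e$, and is called \emph{inverted}.

Suppose that $K$ is small. Erase all vertices of valence two, other than the base vertex and those carrying an inverted edge. This gives a finite graph $\Delta(K)$ whose edges are labelled by words, and every element of $K$ is a concatenation of its labels. If $K$ is generated by normal words then these labels are normal, being subwords of the generators or their inverses. A small subgroup has only finitely many letters as elements.

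\begin{definition}
A \emph{pair} $(K,S)$ consists of a hyperfinitely generated $K\le W$ and an internal set of letters $S\subseteq K$. It is \emph{small} if $K$ is small. An \emph{$S$-relation} is a word in $S$ of trivial value. Two words of $K$ are \emph{congruent in $(K,S)$} if they agree modulo the normal closure in $K$ of the $S$-relations.

Let $W_S$ be the quotient of $W$ by the normal closure of the $S$-relations. A word is \emph{$S$-tame} if it equals a normal word in $W_S$, and \emph{tame} if it is $S$-tame for some finite $S$. It is \emph{$S$-reduced} if it has no subword $xsx^{-1}$ with $x\in X\setminus S$ and $s$ an $S$-relation.
\end{definition}

The group $W_S$ is the free product of $\gen{X\setminus S}$ and the group $L_S$ of values of words in $S$. So two $S$-reduced words that are equal in $W_S$ have the same sequence of letters outside $S$, and the intervening words in $S$ have the same values. Normal words are $S$-reduced.

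\begin{lemma}\label{Uniform}
Let $K$ be small and $r$ finite. There is a finite $S$ such that every product of at most $r$ normal words of $K$ is $S$-tame.
\end{lemma}
\begin{proof}
Let $u,v\in K$ be normal and apply (N2). The loops $u^{-1}$ and $v$ separate at a vertex of $\Delta(K)$. By Lemma \ref{Local}(i), $\alpha$ and $\beta$ are read in the core graph within distance $14$ of that vertex. So there are finitely many possibilities for $\alpha$ and $\beta$, hence for $\gamma$. Let $S$ contain the letters of these $\gamma$ and the labels of all core edges within distance $14$ of a vertex of $\Delta(K)$. Then $uv=w$ in $W_S$, and $w$ lies in the small subgroup generated by $S$ and the labels of $\Delta(K)$. Induction on $r$ finishes the proof.
\end{proof}

\section{Closed subgroups}\label{Closed}

\begin{definition}
A subgroup $A\le W$, usually external, is \emph{closed} if it is the union of an increasing sequence $(A_n)_{n<\omega}$ of small subgroups and has the following properties.
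\begin{itemize}
\item[(C1)] It contains the first letter of each of its nonempty words, and the longest common prefix of any two of its words. If it contains a reduced word $uxu^{-1}$, with $x$ a letter of order two, then it contains $u$.
\item[(C2)] For each $n$ and each finite set of letters $S\subseteq A$, there is a finite set $E\subseteq A$ of normal words, beginning and ending with letters outside $S$, such that $A_n\le\gen{E,S}$ and every element of $A_n$ is congruent in $(\gen{E,S},S)$ to an $S$-reduced concatenation of members of $E\cup S$.
\item[(C3)] If only finitely many different letters occur in $a\in A$, then they belong to $A$.
\item[(C4)] Let $a,b\in A$ be concatenations of words taken from a finite set, all of length at most $\ell$. If $a=uwv$ and $b=u'wv'$ are concatenations with $|w|\ge\ell\ge1$, then $u'u^{-1}\in A$.
\end{itemize}
\end{definition}

The trivial subgroup is closed. Taking $S=\emptyset$ in (C2), the elements of $A_n$ are concatenations of words from a finite set of normal words of $A$.

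\begin{proposition}\label{Exists}
Every finite set of normal words is contained in a closed subgroup.
\end{proposition}
\begin{proof}
Let $\cH$ be a countable elementary substructure of the nonstandard universe containing the given words and the system of normal words. Enumerate the normal words in $\cH$. Let $A_n$ be generated by the first $n$ of them, and let $A=\bigcup_nA_n$. The finite graph $\Delta(A_n)$ belongs to $\cH$. So its labels and their first letters lie in $\cH$, hence in $A$. Two reduced loops separate at a vertex of $\Delta(A_n)$, and the middle letter of $uxu^{-1}$ is read on an inverted edge. This gives (C1), and shows that all letters belonging to $A$ lie in $\cH$.

For (C2), let $W_S$ act on the tree with vertex set $W_S/L_S$ in which $(w,x)$, for $x\notin S$, is an edge from $wL_S$ to $wxL_S$. The action on oriented edges is free, and a word is $S$-reduced exactly when its path does not backtrack. Take the subtree spanned by the $A_n$-orbit of the base vertex, and form its quotient by $A_n$. Call a vertex of the quotient special if it is the base vertex, or has a nontrivial group, a valence other than two, or an inverted edge. By Grushko's theorem the special vertices cut the quotient into finitely many arcs.

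Each oriented arc is traced by a subword of a generator or its inverse, beginning and ending outside $S$. This subword depends only on the arc, because it is normal and the arc determines its letters outside $S$ and the values of the intervening words. Let $E$ be the set of these subwords. It is finite and lies in $\cH$, so $E\subseteq A$. Every element of $A_n$ is a product of members of $E\cup S$ that follows a path in the subtree. This path can backtrack only at a subproduct $ese^{-1}$ with $e\in E$ and $s$ of trivial value. Deleting such subproducts gives (C2).

\medskip\noindent\emph{Claim 1.} If $a\in A$ is a concatenation of words of length at most $\ell$ from a finite set, then this set can be chosen to consist of normal words in $\cH$.

\noindent\emph{Proof of Claim 1.} Suppose that the set has $k$ elements and $a\in A_n$. Each label of $\Delta(A_n)$ used in $a$ inherits a factorization with at most $k+2$ different factors, all of length at most $\ell$. Among its factorizations with at most $k+2$ different factors, $\cH$ contains one whose longest factor is as short as possible. Use these factorizations.

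\medskip
Taking $\ell=1$ gives (C3), and hence (C4) for finite $\ell$. For infinite $\ell$ we cut the given words into pieces of length at most $\ell/10$ and apply Claim 1. Then (C4) follows from the next claim.

\medskip\noindent\emph{Claim 2.} Let $E\subseteq\cH$ be a finite set of nonempty normal words of length at most $\ell$. If $a=uwv$ and $b=u'wv'$ are concatenations of members of $E$ and $|w|\ge10\ell$, then $u'u^{-1}\in A$.

\noindent\emph{Proof of Claim 2.} We use induction on $|E|$. The two factorizations cover $w$ by $a$-blocks and by $b$-blocks. Call a position in $w$ \emph{$a$-rational} if the prefix of $a$ ending there lies in $A$, and likewise for $b$. It suffices to find a position that is both $a$-rational and $b$-rational.

Start with a block containing a middle letter of $w$. Whenever the current block overlaps a block of the other kind that is more than twice as long, move to that block. The lengths of the blocks visited add up to less than $2\ell$, so we stay well inside $w$. We stop at an $a$-block $e$, say, such that all $b$-blocks overlapping it have length at most $2|e|$. If $|e|$ is finite, the letters of all these blocks lie in $\cH$ and we are done. So let $|e|$ be infinite.

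Suppose first that a $b$-block $e'$ overlaps $e$ in at least $|e|/20$ letters. Cut $e$ into $50$ nearly equal pieces in $\cH$. One of them, $f$, lies in the overlap, and it starts at an $a$-rational position. Cut $e'$, in $\cH$, into finitely many intervals of length at most $|f|/2$. In each interval, the first position at which an occurrence of $f$ starts (if any) lies in $\cH$, and so is $b$-rational. By the theorem of Fine and Wilf \cite{FW}, any period of $f$ that is at most $|f|/2$ is a multiple of its least period $t$. So the word between two starting positions in the same interval is a power of the prefix of $f$ of length $t$, and this prefix lies in $\cH$. Thus every occurrence of $f$ in $e'$ starts at a $b$-rational position, and we are done.

Otherwise $e=sms'$, where $|s|,|s'|<|e|/20$ and $m$ is a concatenation of whole $b$-blocks from $E'=\{f\in E:|f|<|e|/20\}$. By elementarity, $\cH$ contains a decomposition $e=s_0m_0s_0'$ with $|s_0|,|s_0'|<|e|/20$ and $m_0$ a concatenation of members of $E'$. The words $m$ and $m_0$ overlap in more than $9|e|/10$ letters. Since $e\notin E'$, induction gives $s_0^{-1}s\in A$, and so $s\in A$. Hence $m$ starts at a position that is both $a$-rational and $b$-rational.
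\end{proof}

For closed $A$, let $A^+$ be the union of the groups $\gen{A_n,U}$, where $U$ ranges over the finite sets of letters. By (C1), nonempty words of $A$ begin and end with letters of $A$. So if $U\cap A=\emptyset$, then $\gen{A_n,U}=A_n*\gen U$, and its elements are concatenations of words of $A_n$ and letters of $U$. Put
$$H(A)=\{g\in\sG:\text{the word of $g$ lies in }A^+\}.$$

\begin{lemma}\label{Tame}
Let $A$ be closed and let $b\in A^+$ be tame. Then the normal word $w$ with the same value lies in $A^+$, and is congruent to $b$ in a small pair contained in $A^+$. In particular $H(A)$ is a subgroup of $\sG$.
\end{lemma}
\begin{proof}
Choose $n$ and a finite $S$ such that $b=w$ in $W_S$, $b\in\gen{A_n,S}$ and $S_0:=S\cap A\subseteq A_n$. Take $E$ from (C2) for $n$ and $S_0$. By (C1), its members begin and end outside $S$. Among the products $s_0b_1s_1\cdots b_ks_k$, with $b_j\in A_n$ and $s_j\in\gen S$, that are congruent to $b$ in $(\gen{E,S},S)$, choose one with $k$ minimal. Replace each $b_j$ by the concatenation given by (C2).

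By minimality each of these concatenations involves a member of $E$. Also, the word in $S$ between the last such member in $b_j$ and the first in $b_{j+1}$ has nontrivial value. Otherwise $s_j$ would be congruent to an element of $\gen{S_0}\le A_n$, and we could lower $k$. We have therefore obtained an $S$-reduced word $s_0'e_1s_1'\cdots e_ms_m'$, with $e_i\in E$ and $s'_i\in\gen S$, that is equal to $w$ in $W_S$. So $w$ arises from it by replacing maximal subwords in $S$ by words of the same value. Those inside the $e_i$ are normal, so they do not change. This proves the first assertion. The second follows because a product of two normal words is tame, by (N2).
\end{proof}

The next proposition is the heart of the argument. Parts (i) and (ii) say that a closed subgroup is locally a free factor of $W$. Part (iii) controls what the splitting does to normal words.

\begin{proposition}\label{Split}
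Let $A$ be closed and let $K_0$ be generated by finitely many normal words. There are a small $B\le A$, a finite set of letters $U$ disjoint from $A$, finitely many nontrivial words $x_1,\dots,x_d$, and a finite set of letters $S$, such that:
\begin{itemize}
\item[(i)] $K_0\le K:=B*\gen U*\gen{x_1}*\dots*\gen{x_d}$, and $K\cap X\subseteq B\cup U$;
\item[(ii)] $\gen{B',K}=B'*\gen U*\gen{x_1}*\dots*\gen{x_d}$ for all small $B'$ with $B\le B'\le A$;
\item[(iii)] every normal word of $K$ is a product $y_1\cdots y_m$ of elements of $B*\gen U$ and words $x_i^{\pm1}$, in which every subproduct $y_jy_{j+1}\cdots y_k$ is $S$-tame.
\end{itemize}
\end{proposition}
\begin{proof}
Let $B_0\le A$ be generated by finitely many normal words $g_j$, and put $K=\gen{B_0,K_0}$. We first decompose this $K$ as in (i) and (iii), with $B\ge B_0$. We may assume that the $g_j$ are closed under inversion and include the letters belonging to $K\cap A$.

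Starting from $\Delta(K)$, we construct a sequence of finite graphs labelled by words, each with fundamental group $K$. In each of them, every $g_j$ is the concatenation of the labels along a \emph{distinguished loop}. By an \emph{occurrence} of a path we mean an occurrence in a distinguished loop. A \emph{stop} is a position in such a loop between two edges or at an end, and its \emph{address} is the word read up to it. The stop is \emph{rational} if its address lies in $A$. Reversing the loop does not affect rationality. An oriented edge is \emph{bad} if some occurrence of it starts at an irrational stop. We maintain the following property, which $\Delta(K)$ has:
\begin{itemize}
\item[$(*)$] the labels of distinct bad edges with the same origin have distinct first letters.
\end{itemize}

Suppose that there is a bad edge. Choose one, $e$, whose label has maximal length $\ell$. Extend any occurrence of $e$ to a maximal subpath all of whose edges have labels of length at most $\ell$. The ends of this subpath are rational, so its label lies in $A$. By (C4), the occurrences of $e$ all start at addresses in a single coset $Au$. In particular they all start at irrational stops. By (C3) we have $\ell>1$, so $e$ is not inverted.

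Let $p$ be the longest path that immediately precedes every occurrence of $e$. Considering the first occurrence in a loop, we see that $p$ does not contain $e$. For any final segment $q$ of $p$, the occurrences of $qe$ also start in a single coset.

\medskip\noindent\emph{Claim 1.} The occurrences of $pe$ start at rational stops.

\noindent\emph{Proof of Claim 1.} If not, none of them starts a loop. By maximality, two of them are preceded by distinct edges, and the reverses of these edges are bad. By $(*)$ the two addresses $u,u'$ end with different letters, so $uu'^{-1}\in A$ is a concatenation. As $u'\lambda(pe)$ is reduced, the longest common prefix of $uu'^{-1}$ and $g_j=u\lambda(pe)\cdots$ is $u$. Then $u\in A$ by (C1), a contradiction.

\medskip\noindent\emph{Claim 2.} After replacing $p$ by a final segment, Claim 1 still holds and no path $\bar e\omega e$ occurs in which $\omega$ has fewer than twice as many edges as $p$.

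\noindent\emph{Proof of Claim 2.} Suppose that such a path occurs. Then so does $\bar e\bar\omega e$. Since $p$ precedes each $e$ and $\bar p$ follows each $\bar e$, we get $\omega=\bar\omega$. Distinguished loops do not backtrack, so $\omega=\bar qfq$, where $f$ is inverted and $q$ is a proper final segment of $p$. Write the label of the loop as $g_j=uxv$ with $x=\lambda(f)$. This loop and its reverse contain occurrences of $e$ with addresses $ux\lambda(q)$ and $v^{-1}x\lambda(q)$. Hence $v^{-1}u^{-1}\in A$, and $uxu^{-1}=g_jv^{-1}u^{-1}\in A$. By (C1), $u$ and $x$ lie in $A$. So the occurrences of $qe$ start at rational stops. Replace $p$ by the shortest $q$ that arises in this way.

\medskip
By Claim 2, $p$ contains neither $e$ nor $\bar e$, and the occurrences of $pe$ and $\bar e\bar p$ are pairwise disjoint. We \emph{slide} $e$ along $p$. That is, we replace $e$ by an edge $e'$ from the origin of $p$ to the end of $e$, labelled $\lambda(pe)$. In the distinguished loops we replace $pe$ by $e'$, and $\bar e\bar p$ by $\bar e'$. The fundamental group is unchanged. The edge $e'$ is not bad. Its reverse has the same origin and first letter as $\bar e$, and is bad only if $\bar e$ was. No other edge becomes bad. So $(*)$ persists and there are fewer bad edges.

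After finitely many slides no bad edge remains. The distinguished loops then cover a subgraph $\Delta_0$ whose labels lie in $A$. Let $B$ be its fundamental group, and let $U=(K\cap X)\setminus A$. The loops at the base vertex labelled by $U$ were never slid, since $\ell>1$, and they lie outside $\Delta_0$. Extend a maximal tree of $\Delta_0$ to a maximal tree of the whole graph. The remaining edges provide $x_1,\dots,x_d$, and (i) holds.

Let $K^\sharp$ be the small subgroup generated by the labels of $\Delta(K)$. The labels of all edges at all stages, and of all subpaths of the paths $p$, are normal words of $K^\sharp$. A normal word $y\in K$ labels a loop in $\Delta(K)$ whose initial subpaths have normal labels in $K^\sharp$. At each slide, replace $e$ by $\bar pe'$ and $\bar e$ by $\bar e'p$ in this loop, without cancelling. The label of an initial subpath of the new loop is the label of an old one multiplied by the label of a subpath of $\bar p$. In the end, insert between consecutive edges the path in the maximal tree to the base vertex and back. This writes $y=y_1\cdots y_m$ with factors as in (iii). Each $y_1\cdots y_j$ is a product of at most $r$ normal words of $K^\sharp$, for a finite $r$ independent of $y$. Lemma \ref{Uniform}, applied with $2r$, gives (iii).

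It remains to choose $B_0$ so that (ii) holds. Write $K=B*C$, where $C=\gen{U,x_1,\dots,x_d}$ is a free product of $s$ infinite cyclic groups and $t$ groups of order two. Among all decompositions constructed above, for all $B_0$, take one that minimizes $2s+t$. Given $B'$, repeat the construction with some $B_0'\ge B'$, obtaining $\gen{B_0',K_0}=B''*C'$ with invariants $s',t'$. This group is generated by $B''$ and $C$, so $C'$ is a quotient of $C$. Abelianizing gives $s'\le s$ and $s'+t'\le s+t$, so $C'\cong C$ by minimality. Finitely generated free products of cyclic groups are Hopfian. By transfer, the natural surjection from the abstract free product $B''*C$ onto $B''*C'$ is injective. As $B'\le B''$, this proves (ii).
\end{proof}

\section{Generic evaluations, and the proof of the main theorem}\label{Generic}

Let $(K,S)$ be a pair. A \emph{relative basis} is a family of nontrivial words $x_i$ such that $K$ is the free product of $\gen S$ and the groups $\gen{x_i}$. A maximal tree of the core graph provides one. We use the following classical form of Nielsen's theorem. It follows from the generators of the automorphism group of a free product \cite{FR}, or by folding the graph of one basis onto that of the other.

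\begin{fact}\label{Nielsen}
Any two relative bases are connected by permutations, inversions, and moves $x_i\mapsto kx_ik'^{-1}$. Here $k,k'$ lie in the subgroup generated by $S$ and the other $x_j$, and $k=k'$ if $x_i$ has order two.
\end{fact}

An element of $Z$ is \emph{fresh} for $K$ if no power of it occurs in a word of $K$.

\begin{definition}
Choose a relative basis $(x_i)$ of $(K,S)$ and fresh \emph{tags} $z_i,z_i'\in Z$. The tags are all distinct, except that $z_i=z_i'$ when $x_i$ has order two. Let $\nu:\widetilde K\to\sG$ be the homomorphism that agrees with $\pi$ on the preimage of $\gen S$ and satisfies
$$\nu(\tilde x_i)=z_i\,\pi(\tilde x_i)\,z_i'^{-1}$$
for every lift $\tilde x_i$ of $x_i$. It exists because the tags centralize $N$. A \emph{generic evaluation} of $(K,S)$ is such a map followed by an internal automorphism of $\sG$.
\end{definition}

\begin{lemma}\label{Unique}
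Any two generic evaluations of $(K,S)$ differ by an internal automorphism of $\sG$. If $w,w'$ are congruent in $(K,S)$, a generic evaluation takes the same value on $(w,g)$ and $(w',g)$.
\end{lemma}
\begin{proof}
Changing the tags, or permuting and inverting the basis, amounts to permuting $Z$. The move $x_i\mapsto kx_ik'^{-1}$ is matched by
$$z_i\mapsto\nu(\tilde k)z_i\pi(\tilde k)^{-1},\qquad z'_i\mapsto\nu(\tilde k')z'_i\pi(\tilde k')^{-1},$$
which is an automorphism by Fact \ref{Basic}(ii). For the second assertion, $(w'w^{-1},1)$ is a product of conjugates in $\widetilde K$ of elements $(s,1)$ with $s$ an $S$-relation, and $\nu(s,1)=1$.
\end{proof}

\begin{lemma}\label{Tag}
Let $A$ be closed, and let $(K,S)$ be a pair with $A\subseteq K$ and $A\cap X\subseteq S$. There are a closed subgroup $A'$, a generic evaluation $\nu$ of $(K,S)$, and an isomorphism $H(A)\to H(A')$ with the following property. It sends $g$ to $\nu(\hat g)$ whenever the word of $g$ lies in some $\gen{A_n,U}$ with $U\subseteq S$ finite.
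\end{lemma}
\begin{proof}
In the core graph of $K$, put $\tau(e)=\lambda(e)$ for the loops at the base vertex labelled by $S$. Give every other oriented edge $e$ its own fresh tag $z_e$, and put $\tau(e)=z_e\lambda(e)z_{\bar e}^{-1}$. This defines an embedding $\tau:K\to W$ which introduces no cancellation and is undone by erasing the tags. It takes normal words to normal words. Lift it by setting $\tilde\tau(w,g)=(\tau(w),g')$, where $g'$ is the unique element over the value of $\tau(w)$ that becomes $g$ when the tags are killed.

The map $\nu=\pi\tilde\tau$ is a generic evaluation. To see this, take the relative basis given by a maximal tree, and let $t_e$ be the path in the tree from the base vertex to the origin of $e$. Then $\nu$ is the evaluation for this basis followed by $z_e\mapsto\tau(t_e)z_e\lambda(t_e)^{-1}$, for the tagged edges $e$ outside the tree. Here the values of $\tau(t_e)$ and $\lambda(t_e)$ are lifted to $\sG$ so that they agree when the tags are killed. This is an automorphism by Fact \ref{Basic}(ii), since $\tau(t_e)$ involves only tags of tree edges.

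Put $A'=\tau(A)$. By (C1), the first $j$ letters of a word $a\in A$ belong to $A$, for every finite $j$. Hence
\begin{itemize}
\item[$(\dagger)$] $a$ and $\tau(a)$ have the same prefixes and the same suffixes of finite length.
\end{itemize}
In particular $A'\cap X=A\cap X$. We check that $A'$ is closed. By $(\dagger)$, $\tau$ preserves first letters and longest common prefixes in $A$. If $\tau(a)$ is an involution, then $a=uxu^{-1}$ with $u,x\in A$, and $\tau(a)=\tau(u)x\tau(u)^{-1}$. This gives (C1). For (C2), given a finite $S_0\subseteq A\cap X$, use $\tau(E)$. A concatenation of members of $E\cup S_0$ can fail to be $S_0$-reduced only at a junction between two members of $E$, and by $(\dagger)$ these junctions do not change. If $\tau(a)$ has finitely many different letters then so does $a$, and $\tau(a)=a$. This gives (C3), and (C4) for finite $\ell$.

Let $\tau(a)=uwv$ and $\tau(b)=u'wv'$ be as in (C4), with $\ell$ infinite. The tags mark where each word $\tau(e)$ begins and ends. After trimming at most two letters from each end of $w$, we may assume that $u,u',w$ are images of edge paths. Erase the tags, obtaining $u_0,u_0',w_0$ with $|w_0|\ge\ell/4$. The words $a,b$ are concatenations of words from a finite set, which we can cut to length at most $\ell/4$. By (C4) for $A$ we have $u_0'u_0^{-1}\in A\subseteq K$. So the paths $u_0$ and $u_0'$ end at the same vertex, and $u'u^{-1}=\tau(u_0'u_0^{-1})\in A'$. Thus $A'$ is closed.

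For finite sets of letters $U$ disjoint from $A$, the maps $\tau*\mathrm{id}:A_n*\gen U\to\tau(A_n)*\gen U$ combine to an isomorphism $\theta:A^+\to A'^+$. Similarly $\tilde\tau$ and the identity combine to a lift $\tilde\theta$, which is the identity over every subgroup generated by finitely many letters.

Any $w\in A^+$ is a concatenation of letters and normal words of $A$, and $\theta(w)$ is the concatenation of their images, which are normal. By $(\dagger)$, the subwords of length at most $8$ that cross a junction are the same in both. By Lemma \ref{Local}(ii), $w$ is normal if and only if $\theta(w)$ is normal. So $g\mapsto\pi\tilde\theta(\hat g)$ is a bijection $H(A)\to H(A')$.

Let $g,h\in H(A)$. By Lemma \ref{Tame}, $\hat g\hat h$ and $\widehat{gh}$ differ by a product of conjugates of elements $(s,1)$, within a small pair in $A^+$. As $\tilde\theta$ fixes these elements, the bijection is a homomorphism. Finally $\tilde\theta=\tilde\tau$ over $\gen{A_n,U}$ when $U\subseteq S$.
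\end{proof}

Let $g$ be a finite tuple in $\sG$ and $\phi$ a formula. A small pair $(K_0,S_0)$ \emph{decides} $\phi(g)$ if $K_0$ contains the words of $g$ and
$$\sG\models\phi(g)\leftrightarrow\phi(\nu(\hat g))$$
for every generic evaluation $\nu$ of every pair $(K,S)$ with $K\supseteq K_0$ and $S\supseteq S_0$.

\begin{theorem}\label{Elementary}
Let $A$ be closed. Then:
\begin{itemize}
\item[(i)] $H(A)$ is an elementary subgroup of $\sG$;
\item[(ii)] for every formula $\phi$ and tuple $g$ in $H(A)$, some small pair contained in $A^+$ decides $\phi(g)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let (i)$_k$ and (ii)$_k$ be these statements for all closed $A$ and all formulas of quantifier rank at most $k$. Lemma \ref{Tame} gives (i)$_0$.

\medskip\noindent\emph{Claim 1.} (i)$_k$ implies (ii)$_k$.

\noindent\emph{Proof of Claim 1.} Let the words of $g$ lie in $\gen{A_n,U}$, with $U$ finite, and suppose that no small pair in $A^+$ decides $\phi(g)$. By saturation there is a pair $(K,S)$, with $K\supseteq A$ and $S\supseteq(A\cap X)\cup U$, whose generic evaluations change the truth value of $\phi(g)$. Lemma \ref{Tag} gives an isomorphism $H(A)\to H(A')$ sending $g$ to $\nu(\hat g)$. This contradicts (i)$_k$ for $A$ and $A'$.

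\medskip\noindent\emph{Claim 2.} (i)$_k$ and (ii)$_k$ imply (i)$_{k+1}$.

\noindent\emph{Proof of Claim 2.} Let $\sG\models\phi(g,h)$, where $\phi$ has rank at most $k$ and $g$ is a tuple in $H(A)$. We must find $h'\in H(A)$ with $\sG\models\phi(g,h')$.

By Proposition \ref{Exists} and (ii)$_k$, some small pair $(K_0,S_0)$ inside a closed subgroup decides $\phi(g,h)$. Enlarging it, we may assume that $K_0$ is generated by normal words, and that it contains a finite set of letters $U_0$ such that the words of $g$ lie in some $\gen{A_n,U_0}$. Take $B,U,x_i,S,K$ from Proposition \ref{Split}. The words of $g$ lie in $A_n*\gen U$ for all large $n$.

Fix lifts $\tilde x_i$. Choose $u_i,u_i'\in\widetilde W$ centralizing $N$, equal when $x_i$ has order two, such that the word $m_i$ underlying $u_i^{-1}\tilde x_iu_i'$ has finite length. For this, write $x_i=uxu^{-1}$ with $x$ a letter if $x_i$ has order two; otherwise put $u=x_i$ and $u_i'=1$. Let $u_i$ be a lift of $u$ multiplied on the right by $\hat c$, where the standard element $c\in G$ corrects the action on $N$. Enlarge the finite set $S$ so that all $m_i$ are $S$-tame. By saturation we can choose tags $z_i,z_i'$ for the $x_i$ that are fresh for $K$, for $\gen S$ and for every $A_n$.

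By Proposition \ref{Split}(ii), for all large $n$ there is a homomorphism $\tilde\sigma$ from the preimage of $\gen{A_n,K}$ to $\widetilde W$ which is the identity over $A_n*\gen U$ and satisfies
$$\tilde\sigma(\tilde x_i)=\hat z_i\,u_i^{-1}\tilde x_iu_i'\,(\hat z_i')^{-1}.$$
The underlying map $\sigma$ on words sends $x_i$ to $z_im_iz_i'^{-1}$, so it has image in $A^+$. Also $\tilde\sigma(\hat g)=\hat g$. Put $h'=\pi\tilde\sigma(\hat h)$.

Let $y$ be the word of $h$. We show that $\sigma(y)$ is $S$-tame. Write $y=y_1\cdots y_m$ as in Proposition \ref{Split}(iii), and perform the following operations for as long as possible:
\begin{itemize}
\item merge two adjacent factors from $B*\gen U$;
\item delete a factor from $B*\gen U$ that is trivial in $W_S$;
\item delete two adjacent factors $x_i^{\pm1}$ that are inverse to each other.
\end{itemize}
They preserve the image of $\sigma(y)$ in $W_S$, and all subproducts stay $S$-tame. At the end, each factor from $B*\gen U$ equals in $W_S$ a nonempty normal word in which no power of a tag occurs. Substitute these words, and substitute normal words for the $m_i$; the latter are nonempty when $z_i=z_i'$. No two powers of the same tag are adjacent in the result, so it is a normal word. Thus $\sigma(y)$ is $S$-tame. By Lemma \ref{Tame}, $h'\in H(A)$, and $\sigma(y)$ is congruent to the word of $h'$ in a small pair in $A^+$.

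Now choose $n$ and a finite set of letters $U'\supseteq U$ disjoint from $A$, and put
$$K_1=A_n*\gen{U'},\qquad S_1=K_1\cap X .$$
By (ii)$_k$, we can make them so large that $(K_1,S_1)$ decides $\phi(g,h')$. We can also arrange that the congruence above holds in $(K_1,S_1)$, that $B\le A_n$, that the words of $g$ lie in $A_n*\gen U$, and that $S_1$ contains the letters of all the $\sigma(x_i)$. Put
$$K_2=A_n*\gen U*\gen{x_1}*\dots*\gen{x_d},\qquad S_2=(A_n\cap X)\cup U .$$
By Proposition \ref{Split}(i), this pair contains $(K_0,S_0)$.

A relative basis of $(A_n,A_n\cap X)$ is also one of $(K_1,S_1)$, and together with the $x_i$ it is one of $(K_2,S_2)$. Give it tags that are fresh for $K_1$ and $K_2$, and use the tags $z_i,z_i'$ for the $x_i$. We obtain generic evaluations $\nu_1$ and $\nu_2$ of the two pairs. Comparing them on the free factors of $K_2$, we find that $\nu_1\tilde\sigma=\chi\nu_2$, where $\chi$ is the automorphism
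$$z_i\mapsto z_i\pi(u_i)^{-1},\qquad z'_i\mapsto z'_i\pi(u'_i)^{-1}.$$
Since $(K_0,S_0)$ decides $\phi(g,h)$, the formula $\phi$ holds of
$$\chi\nu_2(\hat g,\hat h)=\nu_1(\hat g,\tilde\sigma(\hat h))=\nu_1(\hat g,\widehat{h'}),$$
where the last equality is Lemma \ref{Unique}. Since $(K_1,S_1)$ decides $\phi(g,h')$, we conclude that $\sG\models\phi(g,h')$.

\medskip
The theorem follows from the two claims by induction on $k$.
\end{proof}

We return to the standard group $\Gamma$. The words used for (A) below are modelled on those of Merzlyakov \cite{Merz}.

\begin{corollary}\label{ABC}
Statements (A), (B) and (C) of Proposition \ref{Reduction} hold.
\end{corollary}
\begin{proof}
(A) Suppose that $\Gamma\models\psi(g,z_1,\dots,z_m)$, where $g$ is a tuple in $\Gamma(Z_0)$ and the $z_i\notin Z_0$ are distinct. By the Tarski--Vaught test it is enough to find $h_1,\dots,h_m\in G$ with $\Gamma\models\psi(g,h_1,\dots,h_m)$. By transfer it is enough to find them in ${}^*G$.

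By Proposition \ref{System} there are $w_1,\dots,w_m\in{}^*G$ whose words have the form $a^{n_1}ba^{n_2}b\cdots$ and infinite length, with positive exponents none of which is used twice. Choose standard $c_i\in G$ such that $h_i=w_ic_i$ centralizes $N$. By Proposition \ref{Exists} and Theorem \ref{Elementary}, a small pair $(K_0,S_0)$ decides $\psi(g,w_1c_1,\dots,w_mc_m)$, regarded as a formula in $g$, the $w_i$ and the $c_i$. Let $K$ be generated by all letters occurring in words of $K_0$. Let $S$ be the finite set consisting of $S_0$ and the letters of $g$ and of the $c_i$. Evaluate using the other letters of $K$ as relative basis.

Then $\nu(\hat g)=g$ and $\nu(\hat c_i)=c_i$. Each $w_i$ has a letter $a^n\notin S$, and a tag $t_i$ of this letter occurs once in $\nu(\hat w_i)$ and nowhere else. Moreover $\nu(\hat w_i)c_i$ centralizes $N$. By Fact \ref{Basic}(ii), the tuple $(\nu(\hat w_i)c_i)_i$ is the image of $(t_i)_i$, and hence of $(z_i)_i$, under an automorphism fixing $g$. So it satisfies $\psi(g,\cdot)$, and therefore so does $(h_i)_i$.

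\medskip
For (B) and (C), apply Theorem \ref{Elementary} to the trivial closed subgroup. The group $H=H(\{1\})$ consists of the elements whose word involves only finitely many different letters, and $\Gamma\prec H\prec\sG$. It contains $z^n$ for all $n\in\sZ$.

Let $\alpha$ be an automorphism of $(\sZ,+,1)$, not necessarily internal. Write $g\in H$ as $g_0z^{n_1}g_1\cdots z^{n_m}g_m$, where the $n_i$ are nonzero, the $g_i$ do not involve $z$, and $g_i\notin N$ for $0<i<m$. The $n_i$ take finitely many values, so the sequence $(\alpha(n_i))$ is internal and we can put
$$\alpha_*(g)=g_0z^{\alpha(n_1)}g_1\cdots z^{\alpha(n_m)}g_m\in H .$$
The expression for $g$ is unique up to moving elements of $N$ across powers of $z$, so $\alpha_*$ is well defined. Reducing a product of two such expressions involves the exponents only through tests $n+n'=0$ and at most one final addition. Hence $\alpha_*$ is an automorphism of $H$. It fixes every element whose exponents $n_i$ are standard, and in particular it fixes $\Gamma$.

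(B) Let $D\subseteq\Z^k$ correspond to a definable subset of $\gen z^k$. By the above, ${}^*D$ is invariant under all automorphisms of $(\sZ,+,1)$. By homogeneity, membership in ${}^*D$ depends only on the type in this structure. By saturation and compactness, $D$ is definable in $(\Z,+,1)$.

(C) By Fact \ref{Basic}(iii), either $C(b)$ lies in a conjugate of $\Gamma(Z\setminus\{z\})$, or its image in $\bar\Gamma$ is cyclic and not conjugate into $\gen z$. In both cases only finitely many powers of $z$ occur in the words of its elements. By transfer, every $\alpha_*$ fixes $C_H(b)$ pointwise. If (C) failed, there would be a nonstandard $n$ and some $y\in C_H(b)$ with $H\models\phi(z^n,y)$. Then $H\models\phi(z^{\alpha(n)},y)$ for all $\alpha$. But $n$ is not algebraic in $(\sZ,+,1)$, so its orbit is infinite. This contradicts the bound $k$.
\end{proof}

Corollary \ref{ABC} supplies the hypotheses of Proposition \ref{Reduction}, and so Lemma \ref{Orth}, Theorem \ref{Main} and Corollary \ref{Many} are proved.

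\begin{thebibliography}{99}
\bibitem{AF} S. Andr\'e and J. Fruchter, \emph{Formal solutions and the first-order theory of acylindrically hyperbolic groups}, J. London Math. Soc. 105 (2022).
\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019), arXiv:1711.08722.
\bibitem{BS} A. Byron and R. Sklinos, \emph{Fields definable in the free group}, Trans. Amer. Math. Soc. Ser. B 6 (2019), arXiv:1512.07922.
\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem{FW} N. J. Fine and H. S. Wilf, \emph{Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965).
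\bibitem{FR} D. I. Fouxe-Rabinovitch, \emph{\"Uber die Automorphismengruppen der freien Produkte I, II}, Mat. Sbornik 8 (1940) and 9 (1941).
\bibitem{Hull} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. 10 (2016).
\bibitem{KM} O. Kharlampovich and A. Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006).
\bibitem{LS} M. C. Laskowski and S. Shelah, \emph{Decompositions of saturated models of stable theories}, Fund. Math. 191 (2006).
\bibitem{Merz} Yu. I. Merzlyakov, \emph{Positive formulae on free groups}, Algebra i Logika 5 (1966).
\bibitem{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{Pillay} A. Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.
\bibitem{PS} A. Pillay and R. Sklinos, \emph{The free group has the dimensional order property}, Bull. London Math. Soc. 49 (2017), arXiv:1604.07034.
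\bibitem{Sela6} Z. Sela, \emph{Diophantine geometry over groups VI: the elementary theory of a free group}, Geom. Funct. Anal. 16 (2006).
\bibitem{Sela7} Z. Sela, \emph{Diophantine geometry over groups VII: the elementary theory of a hyperbolic group}, Proc. London Math. Soc. 99 (2009).
\bibitem{Sela8} Z. Sela, \emph{Diophantine geometry over groups VIII: stability}, Ann. of Math. 177 (2013).
\bibitem{Sela10} Z. Sela, \emph{Diophantine geometry over groups X: the elementary theory of free products of groups}, preprint, arXiv:1012.0044.
\bibitem{Shelah} S. Shelah, \emph{Classification Theory and the Number of Non-isomorphic Models}, 2nd edition, North-Holland, 1990.
\bibitem{Stallings} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).
\end{thebibliography}

\end{document}
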